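\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\uu}{\mathsf u}
\newcommand{\da}{\mathsf a}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\let\ve=\varepsilon
\let\vt=\vartheta
\let\wt=\widetilde
\let\wh=\widehat

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Lattice points in four-dimensional ellipsoids]{A power saving for lattice points in four-dimensional irrational ellipsoids}
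\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P21, 37A17}
\keywords{lattice points; ellipsoid; theta series; horocycle flow; power saving}

\begin{abstract}
We count integer points in the ellipsoid $\theta_1x_1^2+\dots+\theta_4x_4^2\le T$, where the ratios of the coefficients are not all rational and none of them is a Liouville number. We show that the count differs from the volume by $O(T^{1-\delta})$ for some $\delta>0$. More generally, we pass below the square-root exponent $r/4$ for block diagonal forms in $4\le r\le 7$ variables, under a Diophantine condition which is also necessary when there are two blocks.
\end{abstract}
\maketitle

\section{Introduction}

Counting lattice points in a large ellipsoid is among the oldest questions of analytic number theory, and it is equivalent to counting the eigenvalues of a flat torus. For a positive definite real quadratic form $Q$ in $r$ variables, put
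\[
N(T)=\#\{\mathbf x\in\Z^r:Q(\mathbf x)\le T\},\qquad V(T)=\operatorname{vol}\{\mathbf x\in\R^r:Q(\mathbf x)\le T\},
\]
and $P(T)=N(T)-V(T)$. Landau \cite{La15} showed that every form satisfies
\[
P(T)\ll T^{\frac r2-1+\frac1{r+1}}.
\]
Call $Q$ rational if it is a multiple of a form with integer coefficients. The values of such a form lie in an arithmetic progression, so that $P(T)=\Omega(T^{\frac r2-1})$. By work of Walfisz \cite{Wa24} and Landau \cite{La24}, this is the true order when $r\ge5$.

For irrational forms the remainder can be smaller, and the first results of this kind concerned diagonal forms. For these, Jarn\'ik \cite{Ja28} obtained $O(T^{\frac r2-1})$ when $r\ge5$ and $O(T^{1+\ve})$ when $r=4$. Jarn\'ik and Walfisz \cite{JW30} improved the first bound to $o(T^{\frac r2-1})$ in the irrational case. For almost all diagonal forms in $r\ge4$ variables, it is proved in \cite{Ja28} that
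\begin{equation}\label{eqsqrt}
P(T)\ll T^{\frac r4+\ve}.
\end{equation}
Jarn\'ik also studied the block diagonal forms
\begin{equation}\label{eqQ}
Q(\mathbf x)=\theta_1Q_1(\mathbf x_1)+\dots+\theta_kQ_k(\mathbf x_k),\qquad \theta_j>0,
\end{equation}
where $Q_j$ is a positive definite form with integer coefficients in $r_j$ variables and $r=r_1+\dots+r_k$. Let $\mu(\xi)$ be the infimum of those $\mu$ for which $|\xi-a/q|\gg q^{-\mu}$ holds for all fractions $a/q$. Thus $\mu(\xi)\ge2$, and $\mu(\xi)=\infty$ exactly when $\xi$ is rational or a Liouville number. For $k=2$ and $r_1,r_2\ge4$, Jarn\'ik \cite{Ja29} found that the exact exponent of $P(T)$ is
\[
\frac r2-1-\frac1{\mu(\theta_1/\theta_2)-1}.
\]
Further results on these forms are surveyed in \cite{IKKN}.

General irrational forms were treated much later. Bentkus and G\"otze \cite{BG99} proved $P(T)=o(T^{\frac r2-1})$ for $r\ge9$, and G\"otze \cite{Go04} reached $r\ge5$. This confirmed the conjecture of Davenport and Lewis \cite{DL72} that the gaps between the values of such a form tend to zero. Quantitative versions for $r\ge5$ are due to Buterus, G\"otze, Hille and Margulis \cite{BGHM}.

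These works express $P(T)$ as an integral of a theta series and estimate the integrand in absolute value. The theta series is typically of size $T^{r/4}$, so \eqref{eqsqrt} is the limit of such an argument. In four variables this limit coincides with the exponent $\frac r2-1$ of the rational case, which leaves the following question.

\begin{problem}\label{problem}
For which positive definite forms in four variables is $P(T)\ll T^{1-\delta}$ with some $\delta>0$? Is this so for $x_1^2+x_2^2+\sqrt2\,(x_3^2+x_4^2)$, or for $x_1^2+\sqrt2\,x_2^2+\sqrt3\,x_3^2+\sqrt5\,x_4^2$?
\end{problem}

The same obstacle arises in representing integers by an integral quaternary form. There Kloosterman \cite{Kl26} overcame it by finding cancellation between Farey arcs, but an irrational form has no single Farey dissection adapted to it. Unipotent dynamics has been successful in several related problems on pair correlation, where the form is indefinite and its values are confined to a fixed interval; see Eskin, Margulis and Mozes \cite{EMM05}, Marklof \cite{Ma03}, Lindenstrauss, Mohammadi and Wang \cite{LMW23}, and Kim, Marklof and Welsh \cite{KMW26}. We are not aware of any explicit quaternary form for which the bound in Problem \ref{problem} has been established.

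Our first theorem gives this bound for all diagonal forms outside a very thin set, and in particular for both examples.

\begin{theorem}\label{thmfour}
Let $Q=\theta_1x_1^2+\dots+\theta_4x_4^2$ with $\theta_j>0$. Suppose that the ratios $\theta_i/\theta_j$ are not all rational and that none of them is a Liouville number. Then there is $\delta>0$ such that
\[
N(T)=\frac{\pi^2T^2}{2\sqrt{\theta_1\theta_2\theta_3\theta_4}}+O\left(T^{1-\delta}\right).
\]
Consequently, successive values of $Q$ on $\Z^4$ of size $T$ differ by $O(T^{-\delta})$.
\end{theorem}

Hence a diagonal quaternary form with algebraic coefficients admits a power saving if and only if it is irrational. Theorem \ref{thmfour} is a special case of a result on the forms \eqref{eqQ}. For $k\ge2$ we write
\[
\mu(Q)=\max_{i\ne j}\mu(\theta_i/\theta_j),\qquad r_{\max}=\max_jr_j.
\]

\begin{theorem}\label{thmmain}
Let $Q$ be as in \eqref{eqQ} with $k\ge2$ and $r\ge4$. If $\mu(Q)<\infty$ and
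\begin{equation}\label{eqcond}
(r-4)\,\mu(Q)<\min\{r,\ 2(r-r_{\max})\},
\end{equation}
then $P(T)\ll T^{\frac r4-\delta}$ for some $\delta>0$.
\end{theorem}

When $\mu(Q)=2$, condition \eqref{eqcond} says that $r\le7$ and $r_{\max}\le3$. By Roth's theorem, we therefore improve on \eqref{eqsqrt} for every diagonal form in $4\le r\le7$ variables with algebraic coefficients, no four of which are rational multiples of one another. For two blocks the hypothesis cannot be weakened.

\begin{theorem}\label{thmlower}
Let $Q$ be as in \eqref{eqQ} with $k=2$, $r_1\ge r_2$ and $r\ge4$. If $P(T)\ll T^{\beta}$, then
\[
\beta\ge\frac r2-1-\frac{r_2}{2\mu(Q)},
\]
where $1/\infty=0$. Thus $P(T)\ll T^{\frac r4-\delta}$ holds for some $\delta>0$ if and only if $\mu(Q)<\infty$ and $(r-4)\mu(Q)<2r_2$.
\end{theorem}

The exponent $\delta$ is small, and we have not computed it. Our argument does not cover forms without a block structure, nor Liouville ratios when $k\ge3$, so it does not decide Problem \ref{problem} in those cases.

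\subsection{Sketch of the proof of Theorem \ref{thmmain}}

After smoothing, $P(T)$ becomes an integral in $\alpha$ of the theta series of $Q$ at $\alpha+i/T$, against $e(-\alpha T)$. This series is a product of $k$ modular forms. As $\alpha$ varies, we are sampling an automorphic function along a horocycle in a product $X^k$ of quotients of $\SL_2(\R)$. We separate the values of $\alpha$ for which some coordinate is high in a cusp from the rest.

In the cusps we take absolute values. In four variables, H\"older's inequality just fails to give a saving there. The missing power comes from the Diophantine condition, which makes it rare for two coordinates to be high at once. We count these coincidences through pairs of rational approximations, in the manner of Jarn\'ik.

Away from the cusps we need cancellation. Following Venkatesh \cite{Ve10}, we average over short translates along the horocycle and apply Cauchy's inequality. This reduces the matter to equidistribution in $X^k$ with a polynomial rate. For $k=2$ the rate is supplied by the effective Ratner theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}, which is the one deep result that we quote.

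To pass from two factors to any number, we prove in Theorem \ref{thmjoint} that a horocycle segment in $X^k$ equidistributes at a polynomial rate as soon as all its projections to pairs of factors do. The qualitative statement belongs to Ratner's theory of joinings \cite{Ra83}, and our proof uses her observation that nearby horocycles separate by sliding along the flow. We combine it with Bessel's inequality to show that a given bounded function can correlate, at many scales at once, with only a few essentially different orbits. A general effective theorem for products of $\SL_2$ has been announced by Lindenstrauss, Mohammadi and Yang \cite{LMY}; we do not use it.

\subsection{Two estimates for the theta series}

From here to the end of Section \ref{seccusp}, we assume the hypotheses of Theorem \ref{thmmain}. We fix $\mu>\mu(Q)$ such that \eqref{eqcond} still holds with $\mu$ in place of $\mu(Q)$. Then $\mu>2$, $4\le r\le7$, and
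\begin{equation}\label{eqdio}
|\theta_i/\theta_j-a/q|\gg q^{-\mu}\qquad(i\ne j,\ a\in\Z,\ q\ge1).
\end{equation}
For $z$ in the upper half plane, let
\[
\vt_j(z)=\sum_{\mathbf x\in\Z^{r_j}}e(zQ_j(\mathbf x)),\qquad \vt(z)=\prod_{j=1}^k\vt_j(\theta_jz),\qquad \hgt(z)=\max_{\gamma\in\SL_2(\Z)}\im\gamma z.
\]
Note that $\hgt(z)\ge\sqrt3/2$. For real $\alpha$ and large $T$ we write
\[
\tau=\alpha+i/T,\qquad h_j(\alpha)=\hgt(\theta_j\tau).
\]
Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

\begin{theorem}\label{thmbulk}
There is $\eta>0$ with the following property. Let $H=T^\eta$ and $T^{-\frac{19}{40}}\le A\le T^2$. Let $w$ be a smooth function supported in $[A,2A]$, with $w\ll A^{-1}$ and $w'\ll A^{-2}$. Then
\[
\int_\R\vt(\tau)\prod_{j=1}^k\chi\left(\frac{h_j(\alpha)}H\right)e(-\alpha T)w(\alpha)\,d\alpha\ll T^{\frac r4-\eta}.
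\]
\end{theorem}

\begin{theorem}\label{thmcusp}
There are $C,\lambda>0$ such that, for $CT^{-\frac12}\le A\le T^2$ and $H\ge\frac12$,
\[
\int_{\substack{A\le\alpha\le2A\\ \max_jh_j(\alpha)\ge H}}|\vt(\tau)|\,d\alpha\ll AT^{\frac r4+\ve}H^{-\lambda}.
\]
\end{theorem}

Theorem \ref{thmmain} is deduced from these two estimates in Section \ref{secinitial}. They are proved in Sections \ref{secbulk} and \ref{seccusp}, and Theorem \ref{thmlower} is proved in Section \ref{seclower}.

\subsection{Proof of Theorem \ref{thmfour} from Theorem \ref{thmmain}}

Put two variables in the same block when the ratio of their coefficients is rational. This writes $Q$ in the shape \eqref{eqQ} with $k\ge2$. Multiplying $\xi$ by a nonzero rational does not change $\mu(\xi)$, so $\mu(Q)<\infty$. Condition \eqref{eqcond} holds because its left side is zero, and the asymptotic formula follows. It gives $N(T+C_1T^{-\delta})>N(T)$ for a large constant $C_1$, which is the assertion on gaps.

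\begin{notation}
We write $e(z)=e^{2\pi iz}$. The letter $\ve$ stands for an arbitrarily small positive number, not always the same. Implied constants may depend on $Q$, $\mu$, $\ve$ and fixed cutoff functions. Integrals over homogeneous spaces are taken with respect to the invariant probability measure unless another measure is shown.
\end{notation}

\section{Background and auxiliary lemmas}

\subsection{Theta series}

Let $\vt^*(z)=\int_{\R^r}e(zQ(\mathbf x))\,d\mathbf x$, so that $|\vt^*(z)|\asymp|z|^{-r/2}$. Poisson summation gives
\begin{equation}\label{eqpoisson}
\vt(z)=\vt^*(z)\sum_{\boldsymbol\xi\in\Z^r}e(-Q^*(\boldsymbol\xi)/z)
\end{equation}
for a positive definite form $Q^*$.

Put $G=\SL_2(\R)$ and
\[
\uu(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad \da(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},
\]
so that $\da(y)\uu(t)=\uu(yt)\da(y)$. Let $\wt G$ be the metaplectic double cover. Its elements are the pairs $(g,\varphi)$, where $g\in G$ has lower row $(c,d)$ and $\varphi(z)$ is a holomorphic square root of $cz+d$. We lift $\uu(t)$ and $\da(y)$ to $\wt G$ by taking $\varphi>0$. Set
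\[
(\vt_j|(g,\varphi))(z)=\varphi(z)^{-r_j}\vt_j(gz),\qquad \Theta_j(\tilde g)=(\vt_j|\tilde g)(i).
\]
In particular, $\Theta_j(\uu(x)\da(y))=y^{r_j/4}\vt_j(x+iy)$.

The function $\vt_j$ is a holomorphic modular form of weight $r_j/2$; see \cite[\S2]{Sh73}. So its orbit under the preimage of $\SL_2(\Z)$ in $\wt G$ is finite, and consists of functions bounded on $\im z\ge\frac12$. It follows that
\begin{equation}\label{eqtheta}
(\im z)^{r_j/4}|\vt_j(z)|\ll\hgt(z)^{r_j/4}.
\end{equation}
Let $\wt\Gamma$ be the subgroup of that preimage which fixes all the $\vt_j$, and let $\Gamma$ be its image in $\SL_2(\Z)$. Both subgroups have finite index. We put
\[
X=\Gamma\backslash G,\qquad \wt X=\wt\Gamma\backslash\wt G.
\]
Each $\Theta_j$ is a function on $\wt X$, and the kernel of $\wt G\to G$ acts on it by a sign.

\subsection{Lipschitz functions}

Fix a left invariant Riemannian metric on $G$, and use the metrics it induces on $X$, $\wt X$ and their products. Let $\|f\|$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$. Since $\|\mathrm{Ad}\,\uu(t)\|\ll(1+|t|)^2$, we have
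\begin{equation}\label{eqlip}
\dist(x\uu(t),x'\uu(t))\ll(1+|t|)^2\dist(x,x').
\end{equation}
We set $\hgt(\Gamma g)=\hgt(gi)$, and likewise on $\wt X$. The function $\log\hgt$ is Lipschitz, the set $\{\hgt>H\}$ has measure $O(1/H)$, and the injectivity radius at $x$ is $\gg1/\hgt(x)$.

\begin{lemma}\label{lemtrunc}
For $H\ge1$, the function $\phi_j=\Theta_j\cdot\chi(\hgt/H)$ on $\wt X$ has mean zero and satisfies $\|\phi_j\|\ll H^{r_j/4}$.
\end{lemma}

\begin{proof}
Right translation by the preimage of $\mathrm{SO}(2)$ multiplies $\phi_j$ by a nontrivial character, so the mean vanishes. By \eqref{eqtheta}, the holomorphic function $\vt_j|\tilde g$ is $O(\hgt(\tilde g)^{r_j/4})$ on the disc $|z-i|\le\frac12$. Cauchy's estimate gives the same bound for the gradient of $\Theta_j$ at $\tilde g$. Finally, $\chi(\hgt/H)$ has a bounded Lipschitz constant.
\end{proof}

\subsection{Mixing}

\begin{lemma}\label{lemmix}
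There is $\sigma\in(0,\frac12]$ such that, for bounded Lipschitz functions $f,f'$ on $\wt X$ or on $X$,
\[
\int f(x\uu(t))\overline{f'(x)}\,dx=\int f\int\overline{f'}+O\left((1+|t|)^{-\sigma}\|f\|\,\|f'\|\right).
\]
\end{lemma}

This is the usual decay of matrix coefficients. The functions of mean zero in $L^2(X)$ have a spectral gap. So does the complement of $L^2(X)$ in $L^2(\wt X)$, because a central element acts on it by $-1$. For smooth functions and Sobolev norms the estimate is then contained in \cite[\S2.4]{KM96}. The Lipschitz version follows by convolving with a bump function whose radius is a small negative power of $1+|t|$.

\subsection{Effective equidistribution in two factors}

Let $G$ act diagonally on $X^k$ from the right. An orbit is called periodic if its stabilizer is a lattice in $G$, and its volume is the covolume of that lattice. The next lemma is \cite[Theorem 1.1]{LMW} for the arithmetic lattice $\Gamma\times\Gamma$, transported to our quotient by $g\mapsto g^{-1}$.

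\begin{lemma}[Lindenstrauss--Mohammadi--Wang]\label{lemLMW}
There are $B,\kappa>0$ and a Sobolev norm $\mathcal S$, depending only on $X$, with the following property. Let $x$ lie in a compact subset of $X^2$, let $R$ be sufficiently large in terms of this subset, and let $L\ge R^B$. Then at least one of the following holds.
\begin{enumerate}
\item For every $f\in C_c^\infty(X^2)$,
\[
\left|\int_{-1}^0f(x\uu(s)\da(1/L))\,ds-\int f\right|\le\mathcal S(f)R^{-\kappa}.
\]
\item There is $x'\in X^2$ such that $x'G$ is periodic of volume at most $R$ and
\[
\dist(x,x')\le R^B(\log L)^BL^{-1}.
\]
\end{enumerate}
\end{lemma}

Alternative (1) implies that, for some $\kappa'>0$ and all bounded Lipschitz $f$,
\begin{equation}\label{eqLMWlip}
\int_{-1}^0f(x\uu(s)\da(1/L))\,ds=\int f+O\left(\|f\|R^{-\kappa'}\right).
\end{equation}
To see this, multiply $f$ by $\chi(\hgt/H)$ in each coordinate and convolve with a bump function of radius $1/H$. The convolution changes the truncated function by $O(\|f\|/H)$, and the result has Sobolev norm $\ll H^{O(1)}\|f\|$. The same procedure applied to $f=1$ bounds the time spent in the region removed by the truncation. The total error is $\ll\|f\|(H^{-1}+H^{O(1)}R^{-\kappa})$, and we take $H$ to be a small power of $R$.

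\subsection{Shearing}

Let $\cU$ be the set of matrices in $G$ whose entries differ from those of the identity by at most $\frac12$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ and $Y\ge1$, put
\[
|g|_Y=\max\{|b|,\ Y|a-d|,\ Y^2|c|\},\qquad p_g(t)=b+(a-d)t-ct^2.
\]

\begin{lemma}\label{lemshear}
Let $g,g'\in\cU$ and $S,Y\ge1$.
\begin{enumerate}
\item We have $|g^{-1}|_Y=|g|_Y$ and $|gg'|_Y\le4(|g|_Y+|g'|_Y)$.
\item The set $\{g\in\cU:|g|_Y\le S\}$ has Haar measure $O(S^2Y^{-3})$.
\item If $|g|_Y\le S\le Y/10$, then for $x\in X$ and $0\le t\le Y$,
\[
\dist\big(xg\uu(t),\,x\uu(t+p_g(t))\big)\ll S^2/Y.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The off-diagonal entries of $gg'$ are $ab'+bd'$ and $ca'+dc'$, and its diagonal entries differ by $(a-d)a'+d(a'-d')+bc'-cb'$. This gives (1). Part (2) holds because $(b,a-d,c)$ are coordinates on $\cU$ in which Haar measure has bounded density.

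For (3), the identity $d^2-1=bc-d(a-d)$ shows that $|ct+d-1|\le3S/Y$. Moreover,
\[
g\uu(t)=\uu\left(t+\frac{p_g(t)}{ct+d}\right)\begin{pmatrix}(ct+d)^{-1}&0\\c&ct+d\end{pmatrix}.
\]
The last matrix is within $O(S/Y)$ of the identity. Since $|p_g(t)|\le3S$, we also have $p_g(t)/(ct+d)=p_g(t)+O(S^2/Y)$.
\end{proof}

\section{Initial treatment of the remainder}\label{secinitial}

In this section we prove Theorem \ref{thmmain}, assuming Theorems \ref{thmbulk} and \ref{thmcusp}.

\subsection{Smoothing}

Fix a smooth $\psi\ge0$ supported in $[-1,1]$ with integral $1$. For $0<\Delta\le T/2$, set
\[
P_\Delta(T)=\int_\R P(T+\Delta v)\psi(v)\,dv,\qquad \wh\psi(z)=\int_\R\psi(v)e(-zv)\,dv.
\]
Since $N$ is nondecreasing, we have
\[
|P(T)|\le\max_\pm|P_\Delta(T\pm\Delta)|+O\left(\Delta T^{\frac r2-1}\right).
\]
For $\Delta=1/T$ and $r\le7$, the last term is $O(T^{\frac r4-\frac14})$. It is therefore enough to prove that
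\begin{equation}\label{eqgoal}
P_\Delta(T)\ll T^{\frac r4-\delta}\qquad\text{for}\quad \tfrac1{2T}\le\Delta\le\tfrac2T.
\end{equation}

We compare $P_\Delta$ with the much smoother function $P_{\Delta_0}$, where $\Delta_0=T^{\frac9{20}}$, and bound the latter by Landau's method. A fourfold primitive of $P$ is
\[
\mathcal P(T)=\frac1{24}\sum_{\mathbf x\in\Z^r}(T-Q(\mathbf x))_+^4-\frac1{24}\int_{\R^r}(T-Q(\mathbf x))_+^4\,d\mathbf x.
\]
By the bound $J_{r/2+4}(v)\ll v^{-1/2}$ for the Bessel function, the Fourier transform of $(T-Q)_+^4$ at $\boldsymbol\xi\ne0$ is $O(T^{\frac{r+7}4}|\boldsymbol\xi|^{-\frac{r+9}2})$. This is summable over $\Z^r\setminus\{0\}$, so Poisson summation gives $\mathcal P(T)\ll T^{\frac{r+7}4}$. Integrating by parts four times, we obtain
\begin{equation}\label{eqcoarse}
P_{\Delta_0}(T)\ll\Delta_0^{-4}T^{\frac{r+7}4}=T^{\frac r4-\frac1{20}}.
\end{equation}

\subsection{The theta integral}

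For real $l$, Fourier inversion gives
\[
\int_{T+\Delta v\ge l}\psi(v)\,dv=-\frac1{2\pi i}\int_\R e(\tau(l-T))\frac{\wh\psi(\Delta\tau)}\tau\,d\alpha.
\]
We take $l=Q(\mathbf x)$, sum over $\mathbf x\in\Z^r$, and subtract the integral over $\mathbf x\in\R^r$. Doing the same with $\Delta_0$, we find that
\begin{equation}\label{eqint}
P_\Delta(T)-P_{\Delta_0}(T)=-\frac{e^{2\pi}}{2\pi i}\int_\R\big(\vt(\tau)-\vt^*(\tau)\big)e(-\alpha T)\Psi(\alpha)\,d\alpha,
\end{equation}
where $\Psi(\alpha)=(\wh\psi(\Delta\tau)-\wh\psi(\Delta_0\tau))/\tau$. The functions $\wh\psi$ and $\wh\psi'$ decay rapidly in the strip $|\im z|\le1$. Hence
\begin{equation}\label{eqPsi}
\Psi(\alpha)\ll\min\left\{\Delta_0,\ |\alpha|^{-1},\ T^{10}|\alpha|^{-11}\right\},\qquad \Psi'(\alpha)\ll\alpha^{-2}.
\end{equation}

By complex conjugation it suffices to consider $\alpha>0$. Insert a smooth partition of unity $\sum_AW(\alpha/A)=1$, where $W$ is supported in $[1,2]$ and $A$ runs over the integral powers of $\sqrt2$. The terms with $A>T^2$ contribute $O(1)$, by \eqref{eqPsi} and the trivial bound $\vt(\tau)-\vt^*(\tau)\ll T^{r/2}$.

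Consider next the terms with $A<T^{-\frac{19}{40}}$. For $0<\alpha\le CT^{-\frac12}$ we have $\im(-1/\tau)=1/(T|\tau|^2)\gg1$. So \eqref{eqpoisson} gives, for some $c>0$,
\[
\vt(\tau)-\vt^*(\tau)\ll|\tau|^{-\frac r2}\exp\left(-\frac c{T|\tau|^2}\right)\ll T^{\frac r4}.
\]
For $\alpha\ge CT^{-\frac12}$ we use $\vt^*(\tau)\ll T^{r/4}$, together with Theorem \ref{thmcusp} for $H=\frac12$, in which case the condition on the heights is void. These terms therefore contribute
\[
\ll\Delta_0T^{-\frac{19}{40}}T^{\frac r4+\ve}=T^{\frac r4-\frac1{40}+\ve}.
\]

There remain $O(\log T)$ terms with $T^{-\frac{19}{40}}\le A\le T^2$. In each of them, $\vt^*$ contributes $O(A^{-r/2})=O(T^{\frac r4-\frac1{20}})$. By \eqref{eqPsi}, the weight $w(\alpha)=W(\alpha/A)\Psi(\alpha)$ is admissible in Theorem \ref{thmbulk}. With $H=T^\eta$, the function $1-\prod_j\chi(h_j/H)$ vanishes unless $\max_jh_j\ge H$. Theorems \ref{thmbulk} and \ref{thmcusp} thus give
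\[
\int_\R\vt(\tau)e(-\alpha T)w(\alpha)\,d\alpha\ll T^{\frac r4-\eta}+T^{\frac r4-\lambda\eta+\ve}.
\]
Combining these bounds with \eqref{eqcoarse} and \eqref{eqint}, we obtain \eqref{eqgoal} for every $\delta<\min\{\frac1{40},\eta,\lambda\eta\}$. This proves Theorem \ref{thmmain}.

\section{Joint equidistribution and the proof of Theorem \ref{thmbulk}}\label{secbulk}

\subsection{From pairs to all factors}

Given $x^\circ\in X^k$ and $L\ge1$, let $\nu$ be the probability measure defined by
\[
\int f\,d\nu=\frac1L\int_0^Lf(x^\circ\uu(t))\,dt.
\]
For $I\subset\{1,\dots,k\}$, put
\[
\cD_I=\sup_{\|f_j\|\le1}\left|\int\prod_{j\in I}f_j(x_j)\,d\nu(x)-\prod_{j\in I}\int f_j\right|.
\]
Taking some of the $f_j$ equal to $1$ shows that $\cD_I$ increases with $I$.

\begin{theorem}\label{thmjoint}
For every $k\ge2$ there is $c>0$ with the following property. If $1\le R\le L$ and $\cD_I\le R^{-1}$ for all sets $I$ with two elements, then $\cD_{\{1,\dots,k\}}\ll R^{-c}$. The constants depend only on $k$ and $X$.
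\end{theorem}

\begin{proof}
We use induction on $k$. Let $k\ge3$. After replacing $R$ by a small power of itself, we may assume that $\cD_I\le R^{-1}$ for every proper subset $I$, and that $R$ is large. We separate real and imaginary parts, and write each function as its mean plus a function of mean zero. It then suffices to consider
\[
f(x)=f_1(x_1)F(x'),\qquad F(x')=\prod_{j=2}^kf_j(x_j),\qquad x'=(x_2,\dots,x_k),
\]
where the $f_j$ are real, have mean zero, and satisfy $\|f_j\|\le1$. Put $\Lambda=R^c$. As we may change the sign of $f_1$, our task is to derive a contradiction from
\begin{equation}\label{eqbias}
\int f\,d\nu\ge\Lambda^{-1}.
\end{equation}

With $\sigma$ as in Lemma \ref{lemmix}, set
\[
J=\Lambda^3,\qquad S=\Lambda^{6/\sigma},\qquad S_1=8SJ^2,\qquad Y_i=\Lambda^EJ^i\quad(0\le i\le K).
\]
We shall fix first a large $E$, then a large integer $K$, and last a small $c$, all depending only on $k$ and $X$. Implied constants may depend on these choices, but exponents written as $O(1)$ do not. We require at once that $S_1^2/Y_0\le\Lambda^{-3}$.

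\medskip
\emph{Step 1: most points are generic.}
For $s=(s_2,\dots,s_k)\in\R^{k-1}$, define
\[
\omega_j(s_j)=\int f_j(x)f_j(x\uu(s_j))\,dx,\qquad
F_s(x')=\prod_{j=2}^kf_j(x_j)f_j(x_j\uu(s_j))-\prod_{j=2}^k\omega_j(s_j).
\]
As a function of $s$, $F_s(x')$ has a bounded Lipschitz constant. For $1\le i\le K$, divide $[0,Y_i]$ into $U=\lceil S_1\Lambda^3\rceil$ equal intervals, which we call windows. Say that $x'\in X^{k-1}$ is generic if
\begin{equation}\label{eqgeneric}
\left|\frac1{|\mathcal I|}\int_{\mathcal I}F_s(x'\uu(t))\,dt\right|\le\Lambda^{-3}
\end{equation}
for all windows $\mathcal I$ and all $s\in(\Lambda^{-3}\Z\cap[-4S_1,4S_1])^{k-1}$. There are $\ll\Lambda^{O(1)}$ such conditions.

Lemma \ref{lemmix} and \eqref{eqlip}, applied in each coordinate, give
\[
\int F_s(x'\uu(t))F_s(x'\uu(t'))\,dx'\ll S_1^4(1+|t-t'|)^{-\sigma}.
\]
For $t,t'\in[0,Y_K]$, the integrand is a combination of four products of functions of one coordinate, each function having norm $O(Y_K^2)$. Replacing $dx'$ by $d\nu$ therefore changes the integral by $O(Y_K^{2k}R^{-1})$. So the left side of \eqref{eqgeneric} has mean square
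\[
\ll S_1^4(Y_0/U)^{-\sigma}+Y_K^{2k}R^{-1}
\]
with respect to $\nu$. By Chebyshev's inequality,
\begin{equation}\label{eqnongeneric}
\nu\{x:x'\text{ is not generic}\}\ll\Lambda^{O(1)}\left(Y_0^{-\sigma}+Y_K^{2k}R^{-1}\right)\ll\Lambda^{-2},
\end{equation}
provided that $E$ is large and $c$ is small in terms of $E$ and $K$. This fixes $E$.

\medskip
\emph{Step 2: nearby orbits become orthogonal.}
Let $1\le i\le K$ and $Y=Y_i$. Suppose that $x'$ is generic, and that $g=(g_2,\dots,g_k)\in\cU^{k-1}$ satisfies $S<\max_j|g_j|_Y\le S_1$. We claim that
\begin{equation}\label{eqorth}
\frac1Y\int_0^YF(x'\uu(t))F(x'g\uu(t))\,dt\ll\Lambda^{-3}.
\end{equation}
Write $p_j=p_{g_j}$. By Lemma \ref{lemshear}(3), we may replace $x_jg_j\uu(t)$ by $x_j\uu(t+p_j(t))$ with an error $O(\Lambda^{-3})$. On $[0,Y]$ we have $|p_j|\le3S_1$ and $|p_j'|\le3S_1/Y$. Hence, on each of the $U$ windows into which $[0,Y]$ was divided, the vector $(p_j(t))_j$ stays within $O(\Lambda^{-3})$ of one of the points $s$ allowed in \eqref{eqgeneric}. The left side of \eqref{eqorth} is therefore
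\[
\frac1Y\int_0^Y\prod_{j=2}^k\omega_j(p_j(t))\,dt+O(\Lambda^{-3}).
\]
For some $j$, the polynomial $v\mapsto p_j(Yv)$ has a coefficient exceeding $S$ in absolute value. Its degree is at most two, so $|p_j(t)|\le S^{1/2}$ on a proportion $O(S^{-1/4})$ of $[0,Y]$. Elsewhere $\omega_j(p_j(t))\ll S^{-\sigma/2}$ by Lemma \ref{lemmix}, because $f_j$ has mean zero. Since $S^{-1/4}\le S^{-\sigma/2}=\Lambda^{-3}$, the claim follows.

\medskip
\emph{Step 3: many points are biased at every scale.}
Let $\Omega=\{x\in X:\hgt(x)\le\Lambda^2\}$. Let $\cB$ be the set of $x\in\Omega^k$ for which $x'$ is generic and
\begin{equation}\label{eqallscales}
\frac1{Y_i}\int_0^{Y_i}f(x\uu(t))\,dt\ge\frac1{2\Lambda}\qquad(1\le i\le K).
\end{equation}
We bound $\nu(\cB)$ from below by the rising sun argument. The function
\[
\Phi(t)=\int_0^t\left(f(x^\circ\uu(v))-\frac1{2\Lambda}\right)dv
\]
has $\Phi(0)=0$ and $|\Phi'|\le\frac32$, and $\Phi(L)\ge L/(2\Lambda)$ by \eqref{eqbias}. Consider the set of $t\in[0,L]$ such that $\Phi\ge\Phi(t)$ on $[t,L]$. It contains the last time at which $\Phi$ takes any given value in $[0,\Phi(L)]$, so its measure is at least $L/(3\Lambda)$. If $t\le L-Y_K$ belongs to this set, then $x^\circ\uu(t)$ satisfies \eqref{eqallscales}.

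For small $c$ we have $Y_K/L\le Y_K/R\le\Lambda^{-2}$. Testing $\nu$ against $1-\chi(2\hgt(x_j)/\Lambda^2)$ shows that $\nu\{x_j\notin\Omega\}\ll\Lambda^{-2}$. Together with \eqref{eqnongeneric}, this gives
\begin{equation}\label{eqBlarge}
\nu(\cB)\ge\frac1{4\Lambda}.
\end{equation}

\medskip
\emph{Step 4: on $\cB$, the first coordinate nearly determines the others.}
Put $\rho=Y_K^{-3}$, and let $\mathcal Z$ be a maximal $\rho$-separated subset of $\Omega$, so that $\#\mathcal Z\ll\rho^{-3}$. For $z\in\mathcal Z$, let $\cB_z$ be the set of $x'$ such that $(x_1,x')\in\cB$ for some $x_1$ with $\dist(x_1,z)\le\rho$. By \eqref{eqlip} and \eqref{eqallscales}, every $x'\in\cB_z$ satisfies
\begin{equation}\label{eqcorr}
\frac1{Y_i}\int_0^{Y_i}f_1(z\uu(t))F(x'\uu(t))\,dt\ge\frac1{3\Lambda}\qquad(1\le i\le K).
\end{equation}

Cover $\Omega^{k-1}$ by $O(Y_0^{6k})$ products of balls of radius $Y_0^{-2}$. Consider one of them, with centre $\zeta$, and write each point of $\cB_z$ in it as $\zeta g$ with $\dist(g_j,1)\le Y_0^{-2}$. For two such points put
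\[
d_i(\zeta g,\zeta g')=\max_{2\le j\le k}|g_j^{-1}g_j'|_{Y_i}.
\]
Call a set of these points a cluster of level $i$ if $d_i\le8S$ for any two of its members. Since $d_0\ll1$, all the points under consideration form one cluster of level $0$.

We show that, for $1\le i\le K$, a cluster of level $i-1$ is a union of at most $J$ clusters of level $i$. On such a cluster we have $d_i\le J^2d_{i-1}\le S_1$. Suppose that it contains points $y_1,\dots,y_M$ with $d_i(y_m,y_{m'})>S$ for $m\ne m'$. These points are generic, so \eqref{eqorth} applies to any two of them. We average \eqref{eqcorr} over the $y_m$ and use Cauchy's inequality, which gives
\[
\frac1{9\Lambda^2}\le\frac1{Y_i}\int_0^{Y_i}\Bigg(\frac1M\sum_{m=1}^MF(y_m\uu(t))\Bigg)^2dt\le\frac1M+O(\Lambda^{-3}).
\]
Thus $M\le10\Lambda^2\le J$. If $M$ is maximal, every point $y$ of the cluster has $d_i(y,y_m)\le S$ for some $m$. By Lemma \ref{lemshear}(1), the points attached to a given $m$ form a cluster of level $i$, as required.

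It follows that $\cB_z$ is a union of $O(Y_0^{6k}J^K)$ clusters of level $K$. Let $\mathcal E_z\subset X$ be the projection of $\cB_z$ to the coordinate $x_2$. By parts (1) and (2) of Lemma \ref{lemshear}, the $\rho$-neighbourhood of $\mathcal E_z$ has measure
\begin{equation}\label{eqEz}
\ll Y_0^{6k}J^KS^2Y_K^{-3}\le Y_0^{6k}S^2J^{-2K}.
\end{equation}

\medskip
\emph{Step 5: the contradiction.}
Majorize the indicator functions of the ball of radius $\rho$ about $z$ and of the set $\mathcal E_z$ by functions with values in $[0,1]$, of norm $O(1/\rho)$, which vanish outside the respective $\rho$-neighbourhoods. Using $\cD_{\{1,2\}}\le R^{-1}$ and \eqref{eqEz}, we obtain
\begin{align*}
\nu(\cB)&\le\sum_{z\in\mathcal Z}\nu\{x:\dist(x_1,z)\le\rho,\ x_2\in\mathcal E_z\}\\
&\ll\rho^{-3}\left(\rho^3Y_0^{6k}S^2J^{-2K}+\rho^{-2}R^{-1}\right)=Y_0^{6k}S^2J^{-2K}+Y_K^{15}R^{-1}.
\end{align*}
Choose $K$ so that the first term is at most $\Lambda^{-2}$. Then choose $c$ so small that the same is true of the second term and the earlier requirements are met. We get $\nu(\cB)\ll\Lambda^{-2}$, which contradicts \eqref{eqBlarge} for large $R$.
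\end{proof}

\subsection{The horocycles attached to $Q$}

Put
\[
b_j(\alpha)=\da(\theta_j)\uu(\alpha)\da(1/T)=\uu(\theta_j\alpha)\da(\theta_j/T).
\]
Then $b_j(\alpha)i=\theta_j\tau$, and
\begin{equation}\label{eqflow}
b_j(\alpha+t/T)=b_j(\alpha)\uu(t).
\end{equation}

\begin{lemma}\label{lemequi}
There is $c_0\in(0,1]$ with the following property. Let $A\ge T^{-\frac{19}{40}}$, $\ell=\min\{1,A^2\}$ and $A\le\alpha_0\le3A$. For bounded Lipschitz functions $f_1,\dots,f_k$ on $X$,
\[
\frac1\ell\int_{\alpha_0-\ell}^{\alpha_0}\prod_{j=1}^kf_j(\Gamma b_j(\alpha))\,d\alpha=\prod_{j=1}^k\int f_j+O\Bigg(T^{-c_0}\prod_{j=1}^k\|f_j\|\Bigg).
\]
\end{lemma}

\begin{proof}
By \eqref{eqflow}, the left side is an average over a horocycle segment of length $L=\ell T\ge T^{1/20}$. In view of Theorem \ref{thmjoint}, it is enough to treat two factors, say those with $j=1,2$. Let $b=\uu(\alpha_0)\da(\ell)$ and $x_j=\Gamma\da(\theta_j)b$. Then
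\[
\Gamma b_j(\alpha_0+\ell s)=x_j\uu(s)\da(1/L),
\]
so our average is the one in Lemma \ref{lemLMW}, with $x=(x_1,x_2)$.

We first check that $x$ lies in a fixed compact set. Let $\gamma$ be the identity if $A\ge1$, and let $\gamma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ if $A<1$. The imaginary part of $\gamma\da(\theta_j)bi$ is $\theta_j$ in the first case and $A^2\theta_j^{-1}(\alpha_0^2+A^4)^{-1}$ in the second. In both cases it is $\asymp1$. Hence there are integers $n_j$ such that
\[
g_j=\uu(n_j)\gamma\da(\theta_j)b
\]
lies in a fixed compact subset of $G$. As $\Gamma$ has finite index in $\SL_2(\Z)$, the assertion follows. We also note that
\begin{equation}\label{eqrel}
g_2g_1^{-1}=\uu(n_2)\da(\xi)\uu(-n_1),\qquad\xi=(\theta_2/\theta_1)^{\pm1}.
\end{equation}

Apply Lemma \ref{lemLMW} with $R=L^{1/(2B+\mu)}$, and suppose that alternative (2) holds. Put $\epsilon_0=R^B(\log L)^BL^{-1}$. Then $x'=(x_1v_1,x_2v_2)$, where $v_1,v_2\in G$ are within $O(\epsilon_0)$ of the identity. The stabilizer of $x'$ is conjugate to a subgroup of
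\[
\Gamma'=\SL_2(\Z)\cap m^{-1}\SL_2(\Z)m,\qquad m=g_2v_2v_1^{-1}g_1^{-1}=g_2g_1^{-1}+O(\epsilon_0).
\]
So $\Gamma'$ has index $O(R)$ in $\SL_2(\Z)$. In particular, $\Gamma'$ spans $M_2(\mathbb Q)$, and conjugation by $m$ preserves this algebra. By the Skolem--Noether theorem, $m=D^{-1/2}M$ for a primitive integer matrix $M$ of determinant $D$. The Smith normal form shows that the index of $\Gamma'$ is $D\prod_{p\mid D}(1+1/p)$, whence $D\ll R$. Comparing diagonal entries with \eqref{eqrel}, we find that
\[
M_{11}/M_{22}=\xi+O(\epsilon_0),\qquad 1\le M_{22}\ll R^{1/2}.
\]
Now \eqref{eqdio} gives $1\ll\epsilon_0R^{\mu/2}=(\log L)^BL^{-1/2}$, which is false for large $T$. Alternative (1) therefore holds, and \eqref{eqLMWlip} completes the proof.
\end{proof}

\subsection{Cancellation in the theta integral}

We now prove Theorem \ref{thmbulk}. Take
\[
Z=T^{c_0/(2k+1)},\qquad H=Z^{\sigma/6};
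\]
this defines $\eta$. Let $\phi_j$ be as in Lemma \ref{lemtrunc}. Regarding $b_j(\alpha)$ as an element of $\wt G$, put
\[
\phi(\alpha)=\prod_{j=1}^k\phi_j(b_j(\alpha))=T^{-\frac r4}\vt(\tau)\prod_{j=1}^k\theta_j^{r_j/4}\chi\left(\frac{h_j(\alpha)}H\right).
\]
We must show that $\mathcal J=\int\phi(\alpha)e(-\alpha T)w(\alpha)\,d\alpha$ is $O(H^{-1})$.

We have $\phi\ll H^{r/4}\le H^2$. For $0\le t\le Z$, substitute $\alpha+t/T$ for $\alpha$, and then replace $w(\alpha+t/T)$ by $w(\alpha)$. This costs $O(H^2Z/(AT))$, which is $O(H^{-1})$ because $AT\ge T^{1/2}$ and $Z\le T^{1/5}$. We average over $t$ and apply Cauchy's inequality, obtaining
\[
|\mathcal J|^2\ll\frac1A\int_A^{2A}\left|\frac1Z\int_0^Z\phi(\alpha+t/T)e(-t)\,dt\right|^2d\alpha+H^{-2}.
\]
Cover $[A,2A]$ by $O(A/\ell)$ intervals of the kind in Lemma \ref{lemequi}, and expand the square on each. By \eqref{eqflow},
\[
\phi(\alpha+t/T)\overline{\phi(\alpha+t'/T)}=\prod_{j=1}^kf_j(b_j(\alpha)),\qquad f_j(x)=\phi_j(x\uu(t))\overline{\phi_j(x\uu(t'))}.
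\]
The kernel of $\wt G\to G$ acts trivially on $f_j$, so $f_j$ is a function on $X$. By \eqref{eqlip} and Lemmas \ref{lemtrunc} and \ref{lemmix},
\[
\|f_j\|\ll H^{r_j/2}Z^2,\qquad \int f_j\ll H^{r_j/2}(1+|t-t'|)^{-\sigma}.
\]
Lemma \ref{lemequi} now gives
\[
|\mathcal J|^2\ll H^4\left(Z^{-\sigma}+Z^{2k}T^{-c_0}\right)+H^{-2}\ll H^{-2},
\]
and Theorem \ref{thmbulk} follows.

\section{Proof of Theorem \ref{thmcusp}}\label{seccusp}

\subsection{One large height}

Suppose that $\alpha\in[A,2A]$ and $h_i(\alpha)\ge H_1\ge\frac12$. By the definition of the height, there are coprime integers $a$ and $q\ge0$ with $|q\theta_i\tau-a|^2\le\theta_i/(TH_1)$. For large $T$ we have $q\ne0$, and so
\begin{equation}\label{eqapprox}
1\le q\ll(T/H_1)^{\frac12},\qquad |q\theta_i\alpha-a|\ll(TH_1)^{-\frac12}.
\end{equation}
If $C$ is large enough, then $A\ge CT^{-1/2}$ forces $1\le a\asymp qA$. Thus each $q$ admits $O(qA)$ values of $a$, and each pair confines $\alpha$ to an interval of length $O(q^{-1}(TH_1)^{-1/2})$. Summing over $q$, we get
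\begin{equation}\label{eqone}
\operatorname{meas}\{\alpha\in[A,2A]:h_i(\alpha)\ge H_1\}\ll AH_1^{-1}.
\end{equation}

\subsection{Two large heights}

Suppose in addition that $h_j(\alpha)\ge H_2\ge\frac12$ for some $j\ne i$. Let $a',q'$ be the integers given by the analogue of \eqref{eqapprox}, and put
\[
\xi=\theta_j/\theta_i,\qquad D=(H_1H_2)^{\frac12},\qquad n=aq',\qquad n'=a'q.
\]
Then $n\asymp Aqq'\ll AT/D$, and
\begin{equation}\label{eqn}
|n\xi-n'|\le\xi q'|a-q\theta_i\alpha|+q|q'\theta_j\alpha-a'|\ll D^{-1}.
\end{equation}
Given $n$, there are $O(1)$ choices for $n'$, and hence $O(T^\ve)$ quadruples $(a,q,a',q')$ by the divisor bound. Each quadruple confines $\alpha$ to an interval of length
\[
\ll\min\left\{\frac1{q\sqrt{TH_1}},\frac1{q'\sqrt{TH_2}}\right\}\le(qq'TD)^{-\frac12}\ll\left(\frac A{nTD}\right)^{\frac12}.
\]
By \eqref{eqdio}, the integers $n\ge0$ for which \eqref{eqn} is soluble are spaced $\gg D^{1/(\mu-1)}$ apart. The sum of $n^{-1/2}$ over the positive ones with $n\ll AT/D$ is therefore $O((AT/D)^{1/2}D^{-1/(\mu-1)})$. We conclude that
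\begin{equation}\label{eqtwo}
\operatorname{meas}\{\alpha\in[A,2A]:h_i(\alpha)\ge H_1,\ h_j(\alpha)\ge H_2\}\ll AT^\ve(H_1H_2)^{-\frac\mu{2(\mu-1)}}.
\end{equation}

\subsection{Combining the two bounds}

Put $s=\min\{r/2,r-r_{\max}\}$ and $v=(r-2s)/4$. By the choice of $\mu$ we have $2s>(r-4)\mu\ge r-4$, so that $0\le v<1$.

Split the range of integration according to which two of the heights are largest, and according to the dyadic intervals $[H_1,2H_1)$ and $[H_2,2H_2)$ containing them. Here $H_1\ge H_2\ge\frac12$ and $H_1\ge H/2$. The heights are $O(T)$, so there are $O(\log^2T)$ cases. Since $r_{\max}\le r-s$, the bound \eqref{eqtheta} gives
\[
\vt(\tau)\ll T^{\frac r4}H_1^{\frac{r-s}4}H_2^{\frac s4}=T^{\frac r4}H_1^v(H_1H_2)^{\frac s4}
\]
in each case. We bound the measure of the corresponding set by the $v$-th power of \eqref{eqone} times the $(1-v)$-th power of \eqref{eqtwo}. Its contribution is then $O(AT^{\frac r4+\ve}(H_1H_2)^{-\lambda})$, where
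\[
\lambda=\frac{(1-v)\mu}{2(\mu-1)}-\frac s4=\frac{2s-(r-4)\mu}{8(\mu-1)}>0.
\]
As $H_1H_2\ge H/4$, this proves Theorem \ref{thmcusp}.

\section{Proof of Theorem \ref{thmlower}}\label{seclower}

After rescaling, we may suppose that $\theta_1=1$ and $\theta_2=\theta$. Assume that $P(T)\ll T^\beta$; the jumps of $N$ show that $\beta\ge0$. Partial summation gives
\[
\vt(z)-\vt^*(z)=-2\pi iz\int_0^\infty P(v)e(zv)\,dv.
\]
Take $z=m+iy$, where $m$ is a bounded positive integer and $0<y\le1$. Then $\vt^*(z)\ll1$ and $\vt_1(z)=\vt_1(iy)\gg y^{-r_1/2}$. Hence
\begin{equation}\label{equpper}
\vt_2(m\theta+i\theta y)\ll y^{\frac{r_1}2-1-\beta}.
\end{equation}
We compare this with lower bounds for $\vt_2$. If $\theta$ is rational, let $m$ be its denominator. The left side of \eqref{equpper} is then $\gg y^{-r_2/2}$, which gives $\beta\ge\frac r2-1$. From now on $\theta$ is irrational.

\subsection{The case $\mu(\theta)=2$}

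Take $m=1$. A vertical geodesic with an irrational endpoint does not escape into the cusp, so there are arbitrarily small $y$ for which $\hgt(\theta+i\theta y)$ is bounded. A nonzero holomorphic function cannot vanish on an arc, so the continuous function
\[
x\mapsto\max_{1\le v\le2}|\Theta_2(x\da(v))|
\]
on $\wt X$ is positive. It is therefore bounded below on compact sets. Thus $|\vt_2(\theta+i\theta y)|\gg y^{-r_2/4}$ along a sequence $y\to0$, and \eqref{equpper} gives $\beta\ge\frac r2-1-\frac{r_2}4$.

\subsection{The case $\mu(\theta)>2$}

Write $Q_2(\mathbf x)=\frac12\mathbf x^{t}\mathsf M\mathbf x$ with an even symmetric matrix $\mathsf M$. For $(a,q)=1$, let
\[
\mathcal G(a,q,\boldsymbol\xi)=\sum_{\mathbf x\bmod q}e\left(\frac{aQ_2(\mathbf x)+\boldsymbol\xi\cdot\mathbf x}q\right).
\]
Squaring out, we have
\[
|\mathcal G(a,q,\boldsymbol\xi)|^2=q^{r_2}\sum_{\substack{\mathbf h\bmod q\\ \mathsf M\mathbf h\equiv0\,(q)}}e\left(\frac{aQ_2(\mathbf h)+\boldsymbol\xi\cdot\mathbf h}q\right).
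\]
The sum has $O(1)$ terms, so $\mathcal G(a,q,\boldsymbol\xi)\ll q^{r_2/2}$.

Call $q$ good if it is odd, or if it is divisible by a higher power of $2$ than $\det\mathsf M$ is. In the second case, $\mathsf M\mathbf h\equiv0\pmod q$ forces all the entries of $\mathbf h$ to be even. In both cases this congruence implies $Q_2(\mathbf h)\equiv0\pmod q$, and so $|\mathcal G(a,q,0)|\ge q^{r_2/2}$. Poisson summation, with notation as in \eqref{eqpoisson}, gives
\[
\vt_2\left(\frac aq+z\right)=q^{-r_2}\vt_2^*(z)\sum_{\boldsymbol\xi\in\Z^{r_2}}\mathcal G(a,q,\boldsymbol\xi)\,e\left(-\frac{Q_2^*(\boldsymbol\xi)}{q^2z}\right).
\]
If $q$ is good and $\im z/|qz|^2$ is sufficiently large, the term $\boldsymbol\xi=0$ dominates, and
\begin{equation}\label{eqmajor}
|\vt_2(a/q+z)|\gg|qz|^{-\frac{r_2}2}.
\end{equation}

Fix $\mu'$ with $2<\mu'<\mu(\theta)$. There are reduced fractions $a/q_0$, with $q_0$ arbitrarily large, such that $|\theta-a/q_0|\le q_0^{-\mu'}$. Write $q_0=mq$, where $q$ is good and $m$ is a power of $2$ dividing $\det\mathsf M$, and take $y=q_0^{-\mu'}$. Then $m\theta+i\theta y=a/q+z$ with $|z|\asymp\im z\asymp y$, and $\im z/|qz|^2\asymp q_0^{\mu'-2}$ is large. By \eqref{equpper} and \eqref{eqmajor},
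\[
y^{-\frac{r_2}2+\frac{r_2}{2\mu'}}\ll y^{\frac{r_1}2-1-\beta}.
\]
Letting $q_0\to\infty$ and then $\mu'\to\mu(\theta)$, we obtain the stated lower bound for $\beta$.

Finally, if some $\beta<r/4$ is admissible, this lower bound gives $\frac r4-1<\frac{r_2}{2\mu(Q)}$. Hence $\mu(Q)<\infty$ and $(r-4)\mu(Q)<2r_2$. The converse is Theorem \ref{thmmain}, since the right side of \eqref{eqcond} equals $2r_2$ when $k=2$. This completes the proof of Theorem \ref{thmlower}.

\end{document}
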